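\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\db}{\overline\partial}
\newcommand{\ind}{\operatorname{ind}}

\title{Floer homology and stable displacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Floer's intersection theorem. A monotone pair of Lagrangians can be disjoined, after multiplication by the zero section of $T^*\T^k$ for some $k$, if and only if its Floer complex with universal local coefficients is contractible. This rests on a criterion for arbitrary compact subsets of a closed symplectic manifold: they can be stably disjoined if and only if some perturbation of the Cauchy--Riemann equation has no solution of non-positive area. As applications, an open dense set of fibers of every compact toric manifold is stably displaceable, and a product of two non-displaceable Lagrangians can be displaceable.
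\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem of symplectic geometry is to decide whether a subset can be moved off itself by a Hamiltonian isotopy. Since Gromov \cite{Gr} and Floer \cite{Fl}, the main obstructions have come from counting solutions of a Cauchy--Riemann equation. Entov and Polterovich \cite{EP} organized such obstructions through the notion of a heavy set. For toric manifolds, Fukaya--Oh--Ohta--Ono \cite{FOOO} and Woodward \cite{Wo} found non-displaceable fibers at critical points of a potential, and Wu and Xu \cite{WX} proved by vortex Floer theory that the Hori--Vafa critical fibers are heavy.

All these obstructions survive multiplication by the zero section $\T^k\subset T^*\T^k$. A converse must therefore concern the following notion.

\begin{defn}\label{d:stable}
Compact subsets $K_0,K_1$ of a symplectic manifold $M$ are {\bf stably disjoinable} if, for some $k\ge0$, a compactly supported Hamiltonian diffeomorphism of $M\times T^*\T^k$ moves $K_0\times\T^k$ off $K_1\times\T^k$. If this holds for $K_0=K_1=K$, then $K$ is {\bf stably displaceable}.
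\end{defn}

Known displacements come from special geometry. Non-Lagrangian submanifolds of middle dimension, and nowhere coisotropic submanifolds, can be stably displaced by small isotopies \cite{LS,Po,Gu}. Many toric fibers can be displaced by probes \cite{Mc}, extended probes \cite{ABM} or nodal slides \cite{Sc}. Mak, Sun and Varolgunes \cite{MSV} characterized heaviness by relative symplectic cohomology, but this compares two Floer-theoretic notions. To our knowledge, no earlier general theorem produces a displacement from the vanishing of a Floer homology. This is an instance of the question, discussed in \cite{El}, of whether flexibility prevails wherever holomorphic curves give no obstruction.

The purpose of this paper is to prove such a theorem. Throughout, $M$ is closed and connected. The {\it universal Floer complex} of a pair of Lagrangians records the homotopy class and the orientation of each Floer strip. For spin Lagrangians its coefficient ring is the integral group ring of the fundamental group of the path space. See Subsection \ref{s:univ} for the definition, and Section \ref{s:mon} for the usual monotonicity conditions.

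\begin{thm}\label{t:main}
Let $(L_0,L_1)$ be a monotone pair of closed transverse Lagrangians in $M$, with minimal Maslov numbers at least two. The following are equivalent.
\begin{enumerate}
\item $L_0$ and $L_1$ are stably disjoinable.
\item Their universal Floer complex is contractible.
\end{enumerate}
If the minimal Maslov numbers are at least three, these are also equivalent to:
\begin{enumerate}
\item[(3)] Their Floer homology vanishes for every system of local coefficients.
\end{enumerate}
\end{thm}

There is no assumption on dimension, fundamental groups or orientability. Often it suffices to test coefficients of rank one. For a field $\Bbbk$ and a character $\chi:H_2(M,L)\to\Bbbk^\times$, let $HF(L,\chi)$ be the self-Floer homology in which disks are weighted by $\chi$.

\begin{cor}\label{c:fields}
Let $M$ be simply connected, and let $L\subset M$ be a closed connected monotone spin Lagrangian with $\pi_2(M,L)$ abelian. Then $L$ is stably displaceable if and only if $HF(L,\chi)=0$ for every finite field $\Bbbk$ and every $\chi$.
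\end{cor}

Behind Theorem \ref{t:main} is a criterion that requires neither monotonicity nor Lagrangians. We consider strips with boundary on $K_0$ and $K_1$, and add to the Cauchy--Riemann equation a bounded inhomogeneous term of finite rank, which may depend on the whole strip (Definition \ref{d:pert}).

\begin{thm}\label{t:crit}
Let $K_0,K_1\subset M$ be compact, and fix any family $J=(J_t)_{t\in[0,1]}$ of compatible almost complex structures. Then $K_0$ and $K_1$ are stably disjoinable if and only if the Cauchy--Riemann equation has a perturbation with no solution of non-positive symplectic area.
\end{thm}

The ``only if'' part is a form of Gromov's argument. The ``if'' part says that every stable intersection property is witnessed by the Cauchy--Riemann equation.

The method also applies in the presence of spheres of negative Chern number, and uses no virtual technique. Let $M$ be a compact toric manifold, with toric divisors $D_1,\dots,D_N$, also regarded as classes in $H^2(M;\Z)$. For an interior point $\lambda$ of the moment polytope, let $\ell_i(\lambda)$ be the area of the basic disk that bounds the fiber $L_\lambda$ and meets $D_i$. Let $\Gamma_i(\lambda)\subset H^2(M;\Z)$ be the subgroup generated by the $D_j$ with $\ell_j(\lambda)>\ell_i(\lambda)$.

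\begin{thm}\label{t:toric}
If $D_i\in\Gamma_i(\lambda)$ for some $i$, then $L_\lambda$ is stably displaceable. In particular this holds whenever $\min_i\ell_i(\lambda)$ is attained only once, hence for all $\lambda$ outside finitely many hyperplanes.
\end{thm}

Probes and extended probes leave open sets of fibers undecided already in dimension four \cite{ABM}, and toric orbifolds can have open sets of non-displaceable fibers \cite{WW}. Theorem \ref{t:toric} is sharp up to torsion. Indeed, it follows from \cite{WW} that $L_\lambda$ is not stably displaceable if every $D_i$ has infinite order modulo $\Gamma_i(\lambda)$; see Remark \ref{r:sharp}.

A product of heavy sets is heavy when the coefficients agree \cite{EP,WX}. Our last application shows that non-displaceability itself does not pass to products.

\begin{cor}\label{c:PU}
\begin{enumerate}
\item For $r\ge2$, the Lagrangian $PU(r)\subset\CP^{r^2-1}$ is stably displaceable if and only if $r$ is not a prime power.
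\item There are two closed non-displaceable Lagrangians in closed symplectic manifolds whose product is displaceable.
\end{enumerate}
\end{cor}

Non-displaceability of $PU(r)$ for prime powers is known \cite{Sm}. The other values of $r$ are left open in \cite{ME}.

\begin{rem}
We have no bound on $k$, and we do not know whether $k=1$, the convention of \cite{EP}, suffices. Some stabilization is necessary. The boundary of a disk covering more than half of a two-torus satisfies (2) of Theorem \ref{t:main}, but is non-displaceable for reasons of area.
\end{rem}

Several ideas are borrowed. Theorem \ref{t:main} is an analogue for the action functional of the theorems of Farrell \cite{Fa} and Latour \cite{La} on non-singular closed one-forms; compare the role of stable Morse theory in \cite{EG}. The Hahn--Banach argument in Section \ref{s:crit} follows Sullivan's theory of cycles \cite{Su} and Mather's minimizing measures \cite{Ma}. It produces a non-local Hamiltonian of the kind studied in \cite{AFS}, which we make local by adding variables. For Floer homology with group ring coefficients see, for example, \cite{Da}.

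\section{Perturbed strips and the universal Floer complex}

We begin with our conventions.
\begin{itemize}
\item $M$ is embedded in $\R^D$, and $\Pi_x:\R^D\to T_xM$ is the orthogonal projection. Hamiltonian vector fields are defined by $\omega(Y_H,\cdot)=dH$. We write $|v|_t^2=\omega(v,J_tv)$.
\item $Z=\R\times[0,1]$, $Z_S=[-S,S]\times[0,1]$, and $\db u=\partial_su+J_t\partial_tu$.
\item A {\it strip} is a map $u\in W^{1,2}_{\rm loc}(Z;\R^D)$ with values in $M$ and $du\in L^2$, whose trace on $\R\times\{i\}$ lies in $K_i$ for $i=0,1$. Its {\it area} is $\omega(u)=\int_Zu^*\omega$.
\item $\mc H=L^2(Z,e^{-s^2}ds\,dt;\R^D)$ and $\mc D=C_c^\infty(Z;\R^D)$. Supports may meet $\partial Z$.
\end{itemize}

\subsection{Perturbations}

\begin{defn}\label{d:pert}
A {\bf perturbation} consists of a finite-dimensional Euclidean space $E$, a linear map $p\mapsto\hat p$ from $E$ to $\mc D$, and a bounded continuous map $\nu:\mc H\times E\to E$. A {\bf solution} is a pair of a strip $u$ and a vector $p\in E$ such that
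\begin{equation}\label{e:pde}
\db u=\Pi_u\hat p
\end{equation}
and $p=\nu(u,p)$. The perturbation is {\bf positive} if every solution has $\omega(u)>0$.
\end{defn}

Equation \eqref{e:pde} gives the pointwise estimate
\begin{equation}\label{e:energy}
\omega(\partial_su,\partial_tu)=|\partial_tu|_t^2+\omega(\Pi_u\hat p,\partial_tu)\ge\tfrac12|\partial_tu|_t^2-C|\hat p|^2.
\end{equation}

\begin{lemma}\label{l:weak}
Let $u_i$ be strips, or $W^{1,2}$ maps on $Z_{S_i}$ with the same boundary conditions, where $S_i\to\infty$. Suppose that $(u_i,p_i)$ satisfies \eqref{e:pde}, that $p_i\to p$, and that $\omega(u_i)\le A_i\to A$. Then a subsequence, extended by zero, converges in $\mc H$ to a strip $u$ such that $(u,p)$ satisfies \eqref{e:pde} and $\omega(u)\le A$.
\end{lemma}

\begin{proof}
By \eqref{e:pde} and \eqref{e:energy}, $\|du_i\|_{L^2}$ is bounded. On each $Z_S$ a subsequence converges weakly in $W^{1,2}$ and almost everywhere, and the traces converge in $L^2$. For every continuous matrix function $Q$ we then have $Q(t,u_i)\partial_tu_i\rightharpoonup Q(t,u)\partial_tu$. Hence the equation and the boundary conditions pass to the limit. So does the integral of $\omega(\Pi_u\hat p,\partial_tu)$, while the integral of $|\partial_tu|_t^2$ is lower semicontinuous.
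\end{proof}

\subsection{Lagrangian boundary conditions}\label{s:univ}

Now let $K_0=L_0$ and $K_1=L_1$ be closed transverse Lagrangians. Strips satisfying \eqref{e:pde} are smooth (Appendix \ref{s:reg}), and so converge exponentially to intersection points as $s\to\pm\infty$.

Let $\mc B$ be the usual Banach manifold of $W^{1,4}$ strips joining intersection points. Each $u\in\mc B$ has a linearized operator $D_u$, of index $\ind(u)$. Let $\mc A$ be the abelian group generated by the pairs $(u,o)$, where $o$ is an orientation of $\det D_u$, modulo homotopy and the relation $(u,-o)=-(u,o)$. It has one summand $\Z$ or $\Z/2$ for each homotopy class of strips. Linear gluing \cite{FH,Se} makes $\mc A$ an associative ring, graded by the index. The product $vw$ is the concatenation with $v$ on the left, and is zero if the ends do not match. The unit is $1=\sum_x1_x$, the sum of the canonically oriented constant strips.

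A regular $J$-holomorphic strip $v$ of index one is oriented by $\partial_sv$, and so defines an element of $\mc A$. For a monotone pair and generic $J$, let $\delta\in\mc A$ be the sum of all such strips modulo translation. We call $(\mc A,\delta)$ the {\bf universal Floer complex}. It is {\bf contractible} if
\begin{equation}\label{e:contr}
1=\delta\kappa+\kappa\delta\quad\text{for some }\kappa\in\mc A.
\end{equation}
This makes sense even if disks of Maslov index two cause $\delta^2\ne0$. A {\it system of local coefficients} is a graded right $\mc A$-module $N=\bigoplus_xN1_x$. When $\delta^2=0$, its Floer homology is the homology of $n\mapsto n\delta$.

We call $(u,p)$ {\it regular} if the linearization of \eqref{e:pde} in both variables is onto. Near such a point the pairs satisfying \eqref{e:pde} form a manifold of dimension $\ind(u)+\dim E$, with orientation line $\det D_u\otimes\det E$. We fix an orientation of $E$. We use two standard facts \cite{Fl,Oh,MS,Se}.

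\medskip\noindent{\bf (F1) Compactness.} A sequence $(u_i,p_i)$ satisfying \eqref{e:pde}, with $p_i$ bounded and area bounded above, has a subsequence converging to a configuration of the following kind. There is a principal component $(u,p)$ satisfying \eqref{e:pde}, there are chains of $J$-holomorphic strips at its two ends, and there are trees of sphere and disk bubbles. For large $i$, the area and the index of $u_i$ are the sums over the components. Moreover $u_i\to u$ in $\mc H$, and in $\mc B$ if there is no other component. If several inhomogeneous terms are pulled apart along $Z$, the same holds with one principal component for each.

\medskip\noindent{\bf (F2) Gluing.} Let $(w,p)$ be regular, with $w$ oriented and of index $-1$, and let $N$ be a small neighborhood of $(w,p)$ in its moduli space. Let $v$ be a regular $J$-holomorphic strip of index one, attached at either end of $w$. Then the nearby broken and unbroken configurations form a collar $N\times[0,1)$, and the unbroken ones are regular. The glued orientation, $vw$ or $wv$, gives an orientation of $N\times(0,1)$ that depends neither on $v$ nor on the end.

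\medskip
To check the last sign, note that the outward direction is $\partial_sv$ at the left end and $-\partial_sv$ at the right end. In the second case, commuting $\det D_v$ past $\det D_w$ contributes another minus sign.

\section{The displacement criterion}\label{s:crit}

In this section we prove Theorem \ref{t:crit}. In the first three subsections we are given a positive perturbation $(E,\nu)$, and we construct a stable disjunction.

\subsection{A periodic evolution equation}

Choose an orthonormal basis of $\mc H$ in $\mc D$, and let $P_n$ be the projection onto the span of its first $n$ elements. If $u_n\to u$ in $\mc H$, then $P_nu_n\to u$. By Lemma \ref{l:weak}, the perturbation $\nu(P_nu,p)$ is therefore positive for large $n$. So we may assume that
\[
\nu(u,p)=\Psi(q(u),p),\qquad q(u)=\int_Zf(s,t)u(s,t)\,ds\,dt\in\R^n,
\]
where $\Psi$ is bounded and continuous and $f$ is a smooth compactly supported matrix function. Choose $T$ so that $f$ and all $\hat p$ are supported in $|s|<T$. Let $\rho$ be the radial retraction of $E$ onto a closed ball containing the image of $\Psi$. Let $\beta_0$ and $\beta_1$ be smooth functions of integral one, supported in $(-T,T)$ and $(T,T+1)$ respectively.

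We encode the condition $p=\nu(u,p)$ by variables $\theta=(\theta_-,\theta_+)\in W:=(\R^n\oplus E)\oplus E$. Put $p_s=\rho(e^{-s}\theta_+)$ and consider the system
\begin{equation}\label{e:system}
\begin{aligned}
\partial_su&=-J_t\partial_tu+\Pi_u\widehat{p_s}(s,t),\\
\partial_s\theta_-&=-\theta_-+e^{-s}\Big(\int_0^1f(s,t)u(s,t)\,dt,\ \beta_0(s)p_s\Big),\\
\partial_s\theta_+&=\theta_+-e^s\beta_1(s)\Psi(e^s\theta_-).
\end{aligned}
\end{equation}
The last two lines read $\partial_s\theta=B\theta+g$, where $B=(-1)\oplus(+1)$ and $|g|_\infty\le R$ for some constant $R$. All terms depending explicitly on $s$ vanish for $|s|\ge T+1$.

\begin{lemma}\label{l:period}
There is $S>T+1$ with the following property. Let $(u,\theta)$ solve \eqref{e:system} on $[-S,S]$, where $u\in W^{1,2}(Z_S)$ has boundary on $K_0,K_1$, and $\theta$ is absolutely continuous with $|\theta|_\infty\le R$. Then $\omega(u)\ge1/S$.
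\end{lemma}

\begin{proof}
Otherwise take counterexamples with $S_i\to\infty$. On $[-S_i,T]$ the function $e^{-s}\theta_+$ is a constant $p_i$, and $|p_i|_\infty\le R$ by evaluation at $s=0$. Thus $(u_i,\rho(p_i))$ satisfies \eqref{e:pde}. Integrating the second equation from $-S_i$ gives $e^s\theta_-=(q(u_i),\rho(p_i))+O(e^{-S_i})$ for $s\ge T$. Integrating the third up to $S_i$ then gives
\[
p_i-\Psi\big((q(u_i),\rho(p_i))+O(e^{-S_i})\big)=O(e^{-S_i}).
\]
Lemma \ref{l:weak} yields a limit with $\omega(u)\le0$ and $p=\Psi(q(u),\rho(p))$. In particular $\rho(p)=p$, so $(u,p)$ is a solution. This contradicts positivity.
\end{proof}

Fix such an $S$, and regard \eqref{e:system} as $2S$-periodic in $s$.

\subsection{A Lyapunov function}

Let $\mc P$ be the space of $W^{1,2}$ paths in $M$ from $K_0$ to $K_1$, with the $L^2$ topology. Put $\mc X=(\R/2S\Z)\times W\times\mc P$. At $z=(s,\theta,\gamma)\in\mc X$, the right-hand sides of \eqref{e:system} are an $L^2$ vector field $V(z)$ along $\gamma$ and a vector $\Theta(z)=B\theta+g$. Define
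\[
a(z)=\int_0^1\omega(V,\dot\gamma)\,dt,\qquad c(z)=a(z)+\langle B\theta,\Theta\rangle.
\]
By \eqref{e:energy} we have $a\ge-C$ and $c\ge C^{-1}(\|\dot\gamma\|_{L^2}^2+|\theta|^2)-C$. A sequence on which $c$ is bounded therefore has a subsequence along which $\gamma$ converges uniformly and $\dot\gamma$ converges weakly. It follows that the sublevel sets of $c$ are compact. On each of them $\Theta$ is continuous and $V$ is weakly continuous.

Let $\varphi_1,\varphi_2,\dots$ be an orthonormal basis of $L^2([0,1];\R^D)$ consisting of smooth functions, and put $y_j(\gamma)=\langle\gamma,\varphi_j\rangle$. A {\it test function} is a smooth function $h(s,\theta,y_1,\dots,y_m)$, for some $m$, which is bounded together with its first derivatives. Its derivative along \eqref{e:system} is the following function on $\mc X$:
\[
Xh=\partial_sh+\langle\partial_\theta h,\Theta\rangle+\sum_j\partial_{y_j}h\,\langle V,\varphi_j\rangle.
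\]

\begin{prop}\label{p:lyap}
There is a test function $h$ with $c+Xh>0$ on $\mc X$.
\end{prop}

The system \eqref{e:system} does not define a flow. In its place we use the stationary case of the superposition principle.

\begin{thm}[{\cite[Theorem 7.1]{AT}}]\label{t:AT}
Let $\mu$ be a Borel probability measure on $\R^{\mathbb N}$, and let $X=(X^i)$ be a Borel vector field with every $X^i\in L^1(\mu)$. Suppose that $\int\sum_iX^i\partial_ih\,d\mu=0$ for every $h\in C_b^1$ depending on finitely many coordinates. Then for each $A>0$ there is a probability measure on $C([0,A];\R^{\mathbb N})$, with marginal $\mu$ at every time, concentrated on curves whose coordinates are absolutely continuous and satisfy $\dot z=X(z)$ almost everywhere.
\end{thm}

\begin{proof}[Proof of Proposition \ref{p:lyap}]
Suppose that there is no such $h$. We first find a probability measure $\mu$ on $\mc X$ with
\begin{equation}\label{e:closed}
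\int c\,d\mu\le0,\qquad\int Xh\,d\mu=0\quad\text{for every test function }h.
\end{equation}
Given test functions $h_1,\dots,h_r$, consider the convex hull in $\R^{1+r}$ of the points
\[
(c(z)+t,Xh_1(z),\dots,Xh_r(z)),\qquad z\in\mc X,\ t\ge0.
\]
Its closure contains the origin. Otherwise separation gives $\lambda_0c+\sum\lambda_jXh_j\ge\epsilon>0$ with $\lambda_0\ge0$. Since $c$ is bounded below, we may increase $\lambda_0$ slightly and then divide by it, which contradicts our assumption. So for every $\epsilon>0$ there is a finitely supported probability measure with $\int c\le\epsilon$ and $|\int Xh_j|\le\epsilon$ for $j\le r$.

The probability measures with $\int c\le1$ form a compact set, by Prokhorov's theorem. On this set $\int c$ is lower semicontinuous. Each $\int Xh$ is continuous on it, because $Xh$ is continuous on sublevel sets of $c$ and is $O(\sqrt c)$ as $c\to\infty$. The finite intersection property now gives \eqref{e:closed}.

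The coordinate $\Theta_j=\pm\theta_j+g_j$ has a constant nonzero sign on $\{\theta_j>R\}$, and also on $\{\theta_j<-R\}$. Testing \eqref{e:closed} on monotone functions of $\theta_j$ shows that $|\theta|_\infty\le R$ almost surely. Testing on a cut-off of $\frac12\langle B\theta,\theta\rangle$ then gives $\int\langle B\theta,\Theta\rangle\,d\mu=0$. Hence $\int a\,d\mu\le0$.

Embed the circle in $\R^2$, and map $\mc X$ to $\R^{\mathbb N}$ by $(s,\theta,y_1,y_2,\dots)$. This is a continuous injection of a $\sigma$-compact space, hence a Borel isomorphism onto a Borel set. Extend $X$ by zero. By approximation \eqref{e:closed} holds for $h\in C_b^1$, so Theorem \ref{t:AT} applies. Take $A=2SN$ with $N$ a positive integer.

By Fubini's theorem, almost every curve lies in $\mc X\cap\{|\theta|_\infty\le R\}$ at almost every time, and $\|\dot\gamma\|^2_{L^2}$ is integrable along it. Such a curve defines a map $u$ with $\partial_tu\in L^2$ and boundary on $K_0,K_1$. The equations for the $y_j$ say that $\partial_su=V$ weakly, so $u\in W^{1,2}$ and $(u,\theta)$ solves \eqref{e:system}. The coordinate $s$ moves with unit speed, so the curve contains $N-1$ complete periods $[-S,S]$. By Lemma \ref{l:period}, the integral of $a$ along it is at least $(N-1)/S-2SC$. Averaging over the curves gives
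\[
0\ge2SN\int a\,d\mu\ge(N-1)/S-2SC,
\]
which is false for large $N$.
\end{proof}

\subsection{The disjoining isotopy}

Let $h(s,\theta,y)$, with $y\in\R^m$, be given by Proposition \ref{p:lyap}. Put $S^1=\R/2S\Z$ and $U=T^*(W\oplus\R^m)$. Denote the momenta conjugate to $s,\theta,y$ by $s^*,\theta^*,\eta$. The symplectic form is the sum of the terms $d(\text{position})\wedge d(\text{momentum})$. The subspaces
\[
\Lambda_0=\{\theta^*=0,\ y=0\},\qquad\Lambda_1=\{\theta^*=B\theta,\ \eta=0\}
\]
of $U$ are Lagrangian and transverse. On $M\times T^*S^1\times U$, let $\Phi$ be the time-one map of
\[
H_t(x,\eta)=\sum_{j\le m}\eta_j\langle\varphi_j(t),x\rangle,
\]
followed by the time-one map of $h$.

\begin{lemma}\label{l:disj}
$\Phi(K_0\times S^1\times\Lambda_0)$ is disjoint from $K_1\times S^1\times\Lambda_1$.
\end{lemma}

\begin{proof}
Start on $K_0\times S^1\times\Lambda_0$. During the first flow $\eta$ is constant, the point of $M$ follows a path $\gamma$ with $\dot\gamma=Y_{H_t(\cdot,\eta)}(\gamma)$, and $y$ moves from $0$ to $y(\gamma)$. The second flow subtracts $dh$ from the momenta. If we end on $K_1\times S^1\times\Lambda_1$, then $\gamma\in\mc P$, and at $(s,\theta,y(\gamma))$ we have
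\[
\partial_sh=0,\qquad B\theta+\partial_\theta h=0,\qquad\eta=\partial_yh.
\]
Moreover $a=-\int_0^1dH_t(V)\,dt=-\sum_j\eta_j\langle V,\varphi_j\rangle$. Adding up, $c+Xh=0$ at $(s,\theta,\gamma)$. This contradicts Proposition \ref{p:lyap}.
\end{proof}

It remains to pass from $U$ to a cotangent bundle of a torus. Both Hamiltonians grow at most linearly in $w\in U$ and have bounded $w$-derivatives. Multiply them by $\chi(|w|/r)$, where $\chi$ has compact support and equals one on $[0,1]$. The $U$-component of the velocity is then bounded independently of $r\ge1$. As $\Lambda_0$ and $\Lambda_1$ are transverse, a trajectory from $\Lambda_0$ to $\Lambda_1$ stays in a ball whose radius does not depend on $r$. For large $r$ it is therefore a trajectory of the original flows. Thus Lemma \ref{l:disj} holds for Hamiltonians supported over a ball in $U$.

Let $F$ be a Morse function on $\T^{k-1}$, where $2(k-1)=\dim U$. At each intersection point of ${\rm graph}(dF)$ with the zero section, there is a Darboux chart onto a ball in $U$ taking these two Lagrangians to $\Lambda_0$ and $\Lambda_1$. Choose the charts disjoint. After multiplying $F$ by a large constant and rescaling the cotangent fibers, the balls are as large as we wish. Insert our Hamiltonians in every chart. The resulting diffeomorphism moves $K_0\times S^1\times{\rm graph}(dF)$ off $K_1\times\T^k$. Finally, ${\rm graph}(dF)$ is Hamiltonian isotopic to the zero section, and we may cut off the total Hamiltonian away from the compact trace of $K_0\times\T^k$. This proves the ``if'' part of Theorem \ref{t:crit}.

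\subsection{The converse}\label{s:conv}

Suppose that $H_t$ generates a stable disjunction. Pull it back to $M\times\C^k$, so that the zero section becomes $\R^k$, and write $J$ for $J\oplus i$. By the Arzel\`a--Ascoli theorem there is $\epsilon>0$ such that $\int_0^1|\dot w-Y_{H_t}(w)|_t^2\,dt\ge\epsilon$ for every path $w$ from $K_0\times\R^k$ to $K_1\times\R^k$. Fix $T$ with
\begin{equation}\label{e:T}
(2T-2)\epsilon>4\max|H|+1.
\end{equation}
Let $\beta$ be supported in $(-T,T)$, equal to one on $[1-T,T-1]$, with $\int|\beta'|=2$.

For $f\in L^2(Z_T;\C^k)$ there is a solution $v=Gf$ of $\db v=f$ on $Z$, with real boundary values and $dv\in L^2$, such that $G$ is a bounded linear map into $W^{1,2}(Z_T)$. Indeed, expand in the functions $e^{i\pi jt}$ with coefficients in $\R^k$. Take the decaying solution for $j\ne0$, and the solution vanishing at $s=-T$ for $j=0$. Since ${\rm Im}\,v\in W_0^{1,2}(Z)$, the area of $v$ is zero.

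Extend $J_tY_{H_t}$ to a bounded continuous function on $[0,1]\times\R^D\times\C^k$. Then $F(w)=\beta J_tY_{H_t}(w)$ is a bounded continuous self-map of $L^2(Z_T;\R^D\oplus\C^k)$. Take an orthonormal basis of this space consisting of smooth functions supported in $|s|<T$. Let $E_n$ be the span of its first $n$ elements, with projection $P_n$. Write $p=(\hat p,p')\in E_n$, and put $\nu_n(u,p)=P_nF(u,Gp')$.

Suppose that every $\nu_n$ has a solution $(u_n,p_n)$ with $\omega(u_n)\le0$. The $p_n$ are bounded in $L^2$, so by \eqref{e:energy} the maps $w_n=(u_n,Gp_n')$ are bounded in $W^{1,2}(Z_T)$. Hence the $F(w_n)$ lie in a compact subset of $L^2$, and $r_n:=\db w_n-F(w_n)\to0$ in $L^2$. Put $\xi_n=\partial_tw_n-\beta Y_{H_t}(w_n)$, so that $\partial_sw_n=-J\xi_n+r_n$. Then
\[
\tfrac12\|\xi_n\|^2-\tfrac12\|r_n\|^2\le\int_Z\omega(\partial_sw_n,\xi_n)=\omega(u_n)-\int_Z\beta'H_t(w_n)\le2\max|H|.
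\]
On the other hand $\|\xi_n\|^2\ge(2T-2)\epsilon$. For large $n$ this contradicts \eqref{e:T}. So some $\nu_n$ is positive, and Theorem \ref{t:crit} is proved.\qed

\section{From contractions to positive perturbations}

Let $L_0,L_1$ be closed transverse Lagrangians, not necessarily monotone. Fix $J$, a number $\tau>0$, and a function $b:L_0\cap L_1\to\R$. For a strip $u$ from $x$ to $y$ put
\[
\fa(u)=\omega(u)+b(y)-b(x).
\]
We make the following assumptions.

\medskip\noindent{\bf (H1)} Every nonconstant $J_t$-holomorphic sphere, and every nonconstant $J_i$-holomorphic disk on $L_i$, has area greater than $\tau$.

\medskip\noindent{\bf (H2)} Every nonconstant $J$-holomorphic strip has $\fa\ge\tau$. Those with $\fa=\tau$, called {\it minimal}, are regular and of index one.

\medskip\noindent
By compactness there are finitely many minimal strips modulo translation. In this section $\delta\in\mc A$ denotes their sum.

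\begin{prop}\label{p:key}
If {\bf (H1)}, {\bf (H2)} and \eqref{e:contr} hold, then $L_0$ and $L_1$ are stably disjoinable.
\end{prop}

For a finite-dimensional subspace $E\subset\mc D$, let
\[
\mc Z_E=\{(u,p)\ |\ \db u=\Pi_up,\ p\in E,\ \fa(u)\le0\}\subset\mc H\times E.
\]
In a limit as in (F1), each nonconstant component other than the principal one contributes at least $\tau$ to $\fa$, with equality only for a minimal strip. This has two consequences. First, $\mc Z_E$ is closed. Second, the regular points with $\fa=0$ and index zero form an open subset $\mc Z_E^0$, which is a manifold of dimension $\dim E$.

Our aim is to change the projection $\sigma(u,p)=p$ by a bounded amount, so that it has no zero on $\mc Z_E$. An isolated zero $(u,p)\in\mc Z_E^0$ of a continuous map $\mc Z_E\to E$ has a {\it class} $n\cdot(u,o)\in\mc A$, where $n$ is the local degree for the orientation $o$. By {\bf (H2)}, the zeros of the projection are the constant strips. Their classes are the $1_x$.

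\subsection{Creating zeros}

The ring $\mc A$ is graded by $(\fa,\ind)$, and $\delta$ has degree $(\tau,1)$. So we may take $\kappa=\kappa_1+\dots+\kappa_r$, where each $\kappa_j$ is an oriented strip of degree $(-\tau,-1)$. Represent the $\kappa_j$ by distinct smooth strips $w_j$ which are constant near both ends, and put $p_j=\db w_j\in\mc D$. By {\bf (H2)}, $p_j\ne0$. As $\mc D$ is dense in $L^4$, we can choose $E$ of dimension at least three, containing the $p_j$, so that every $(w_j,p_j)$ is regular.

A sequence in $\mc Z_E$ converging to $(w_j,p_j)$ loses at most $\tau$ in the limit. So a subsequence either converges in $\mc B$ or breaks off exactly one minimal strip. By (F2), the point $(w_j,p_j)$ has arbitrarily small closed neighborhoods in $\mc Z_E$ shaped like a book. The binding is a closed ball $N$ of dimension $\dim E-1$. There is one page $N\times[0,1]$, attached along $N\times\{0\}$, for each minimal strip $v$ and each end of $w_j$ at which $v$ can be attached. Away from the binding the pages lie in $\mc Z_E^0$.

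Choose the books disjoint and so small that $p$ stays close to $p_j$. After a small change of $\sigma$ that creates no zero, and after passing to smaller books, we have $\sigma\equiv p_j$ on the $j$-th book. Orient $N\times[0,1]$ as in (F2). Choose a map of degree $-1$ from its boundary to $E\setminus\{0\}$ which equals $p_j$ outside the interior of the face $N\times\{0\}$. Cone it off to a map $N\times[0,1]\to E$ with a single zero. Redefine $\sigma$ by this same map on every page. The definitions agree on the binding, so $\sigma$ is continuous.

Each page now carries one zero, of class $-v\kappa_j$ or $-\kappa_jv$. Hence $\sigma$ has finitely many zeros, all in $\mc Z_E^0$ and of local degree $\pm1$. The sum of their classes is
\begin{equation}\label{e:sum}
1-\delta\kappa-\kappa\delta=0.
\end{equation}

\subsection{Cancelling zeros}

By \eqref{e:sum} and the definition of $\mc A$, the zeros can be divided into pairs, each joined by a path in $\mc B$ along which the two local degrees are opposite.

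\begin{lemma}\label{l:paths}
Let $(u_0,p_0),(u_1,p_1)\in\mc Z_E^0$, and let $u_\lambda$ be a path in $\mc B$ from $u_0$ to $u_1$. Then there is a finite-dimensional $E'$ with $E\subset E'\subset\mc D$, and a path in $\mc Z_{E'}^0$ joining the two points, whose projection to $\mc B$ is homotopic to $u_\lambda$ relative to its ends.
\end{lemma}

\begin{proof}
Choose a continuous path $f_\lambda\in L^4(Z;\R^D)$ from $p_0$ to $p_1$ with $\db u_\lambda=\Pi_{u_\lambda}f_\lambda$. By density and compactness there is a finite-dimensional $E_1\subset\mc D$, containing $E$, such that
\[
(u,p)\mapsto\db u-\Pi_u(f_\lambda+p),\qquad p\in E_1,
\]
has surjective linearization at $(u_\lambda,0)$ for all $\lambda$. Choose right inverses continuously in $\lambda$. Approximate $f_\lambda$ uniformly, with fixed ends, by a path $f'_\lambda$ in a finite-dimensional space $E'$ with $E_1\subset E'\subset\mc D$. The implicit function theorem gives a path of regular points $(u'_\lambda,f'_\lambda+p'_\lambda)$, with the same ends and with $u'_\lambda$ close to $u_\lambda$.
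\end{proof}

Take one $E'=E\oplus E''$ that works for all pairs. By Tietze's theorem, extend $p-\sigma$ from $\mc Z_E$ to a bounded continuous map $\nu:\mc H\times E\to E$. On $\mc Z_{E'}$ put
\[
\sigma'(u,p,p'')=(p-\nu(u,p),\,p'').
\]
This map has the same zeros as $\sigma$. They have the same classes, because near each of them $p''$ is a submersion with zero set $\mc Z_E^0$.

Since $\dim\mc Z_{E'}^0\ge3$, the paths of Lemma \ref{l:paths} can be made into disjoint embedded arcs. Thicken them to disjoint closed balls. Each ball contains two zeros of opposite local degree. By Hopf's theorem we can change $\sigma'$ inside the balls so that it has no zero at all.

Extend $(p,p'')-\sigma'$ to a bounded continuous map $\nu':\mc H\times E'\to E'$. A solution of $(E',\nu')$ with $\fa\le0$ would be a zero of $\sigma'$. So every solution has $\fa>0$. By (F1) and the continuity of $\nu'$, there is $\epsilon>0$ such that every solution has $\fa\ge\epsilon$.

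\subsection{Proof of Proposition \ref{p:key}}

Choose an integer $m$ with $m\epsilon>\max b-\min b$. For $S>0$, define a perturbation with parameter space $(E')^m$ by
\[
\hat p(s,t)=\sum_{j=1}^mp_j(s-jS,t),\qquad\nu_S(u,p)=\big(\nu'(u(\cdot+jS,\cdot),p_j)\big)_{j=1}^m.
\]
Suppose that it has solutions with $\omega(u)\le0$ for a sequence $S\to\infty$. By (F1), a subsequence converges to a configuration with $m$ principal components. Each of these is a solution of $(E',\nu')$, and the other components contribute non-negatively to $\fa$. So eventually $m\epsilon\le\fa(u)\le\max b-\min b$, a contradiction. Thus $\nu_S$ is positive for large $S$, and Theorem \ref{t:crit} applies.\qed

\section{Monotone Lagrangians}\label{s:mon}

A pair of closed connected transverse Lagrangians is {\bf monotone} if, for some $\tau>0$, area equals $\tau$ times Maslov index on $\pi_2(M,L_0)$, on $\pi_2(M,L_1)$, and on all loops in the space of paths from $L_0$ to $L_1$ that are based at intersection points. A monotone Lagrangian and a $C^1$-small transverse Hamiltonian perturbation of it form such a pair, since a loop based at a constant path is a disk. Choose $J$ so that all $J$-holomorphic strips are regular \cite{FHS,Oh}.

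\subsection{Proof of Theorem \ref{t:main}}

$(2)\Rightarrow(1)$. For a strip from $x$ to $y$, the number $\omega(u)-\tau\ind(u)$ depends only on $x$ and $y$, and is additive under concatenation. So it equals $b(x)-b(y)$ for some function $b$, and then $\fa=\tau\ind$. Nonconstant holomorphic strips have index at least one, and bubbles have area at least $2\tau$. Thus {\bf (H1)} and {\bf (H2)} hold, and the minimal strips are those of index one. Proposition \ref{p:key} applies.

$(1)\Rightarrow(2)$. This is Floer's invariance argument. Suppose first that a Hamiltonian $H$ on $M$ itself disjoins the pair. Consider $\db u=\beta_T(s)J_tY_{H_t}(u)$ for $T\ge0$, where $\beta_0=0$ and, for large $T$, $\beta_T$ is a cut-off function as in Subsection \ref{s:conv}. Add a small generic inhomogeneous term, vanishing at $T=0$, to make the parametrized moduli spaces regular. Strips of index at most zero have area bounded above, so by the estimate of Subsection \ref{s:conv} none occurs for large $T$. Every solution has index at least $-1$, and a bubble costs at least two. Hence the solutions of index $-1$ form a finite set, with sum $\kappa\in\mc A$. Those of index zero form a one-manifold, whose ends are the constant strips at $T=0$ and the once-broken configurations. Counting ends gives $1=\pm(\delta\kappa+\kappa\delta)$.

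In general, embed a large neighborhood of $\T^k\subset T^*\T^k$ in a torus $\T^{2k}$. Let $\T_1^k$ be a product of Hamiltonian perturbations of the circle factors, each meeting its circle twice. The pair $(L_0\times\T^k,L_1\times\T_1^k)$ is monotone and can be disjoined, and $J\oplus i$ is regular for it. So its universal complex $(\tilde{\mc A},\tilde\delta)$ is contractible. Let $C$ be the ordinary integral Floer complex of $(\T^k,\T_1^k)$, whose differential is zero. A strip in the product is a pair of strips. Forget the homotopy class of the second, and compare its orientation with the coherent one. This defines a unital ring homomorphism from $\tilde{\mc A}$ to the graded tensor product $\mc A\otimes{\rm End}(C)$, taking $\tilde\delta$ to $\delta\otimes1$. Any diagonal entry of the image of a contraction satisfies \eqref{e:contr}.

$(2)\Leftrightarrow(3)$. Here $\delta^2=0$ \cite{Oh}, and clearly (2) implies (3). Conversely, in the module $\mc A/\delta\mc A$ the element $1$ is a cycle. If it is a boundary, then $1=\kappa_1\delta+\delta\kappa_2$ for some $\kappa_1,\kappa_2$. It follows that $\delta\kappa_1\delta=\delta=\delta\kappa_2\delta$, so $\kappa=\kappa_1\delta\kappa_2$ satisfies \eqref{e:contr}.\qed

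\subsection{Proof of Corollary \ref{c:fields}}

As $L$ is orientable, its Maslov indices are even. The fundamental group of the path space is $\pi=\pi_2(M,L)\rtimes\pi_1(L)$. Since $M$ is simply connected, $\pi_1(L)$ is a quotient of $\pi_2(M,L)$ and acts on it by conjugation. Hence $\pi_2(M,L)=H_2(M,L)$, and $\pi$ is a finitely generated abelian group.

Put $R=\Z[\pi]$. The spin structure identifies $\mc A$ with ${\rm End}_R(C)$, where $C$ is the free $\Z/2$-graded $R$-module on the intersection points of $L$ with a small perturbation. We have $\delta^2=w\cdot1$, where $w\in R$ is the difference of the counts of Maslov two disks on the two sides \cite{Oh}. If $C$ is contractible, all $HF(L,\chi)$ vanish.

Suppose that $C$ is not contractible. The elements $r\in R$ for which $r\cdot1$ has the form $\delta\kappa+\kappa\delta$ make up a proper ideal. Let $\mathfrak m$ be a maximal ideal containing it. The field $\Bbbk=R/\mathfrak m$ is finite, being a finitely generated ring.

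We claim that $C\otimes\Bbbk$ is not contractible. Otherwise some $A=\delta\kappa+\kappa\delta$ is the identity modulo $\mathfrak m$. Then $A$ is invertible over $R_{\mathfrak m}$, and it commutes with $\delta$ because $\delta^2$ is central. So $\kappa A^{-1}$ is a contraction over $R_{\mathfrak m}$. Clearing denominators contradicts the choice of $\mathfrak m$.

It follows that $w\in\mathfrak m$, since otherwise the map equal to $\delta/w$ on the even part and to zero on the odd part would be a contraction. So $C\otimes\Bbbk$ is a complex with nonzero homology. The character $\pi\to\Bbbk^\times$ amounts to two characters $\chi_0,\chi_1$ of $H_2(M,L)$, one for each side of the strip, which agree on spheres. The homology is $HF((L,\chi_0),(L,\chi_1))$. This is a unital module over $HF(L,\chi_0)$, so $HF(L,\chi_0)\ne0$. Now apply Theorem \ref{t:main}.\qed

\section{Applications}

\subsection{Toric fibers}

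Let $v_j\in\Z^n$ be the primitive inward normals of the moment polytope. The group $H^2(M;\Z)$ is generated by the $D_j$, with relations $\sum_j\langle\xi,v_j\rangle D_j=0$ for integral covectors $\xi$. Write $\ell_j=\ell_j(\lambda)$.

\begin{proof}[Proof of Theorem \ref{t:toric}]
Say $i=1$. The hypothesis means that there is an integral $\xi$ with
\begin{equation}\label{e:xi}
\langle\xi,v_1\rangle=1,\qquad\langle\xi,v_j\rangle=0\quad\text{whenever }j\ne1\text{ and }\ell_j\le\ell_1.
\end{equation}
If $\ell_1$ is the unique minimum, such a $\xi$ exists because $v_1$ is primitive.

Choose a lattice basis in which $v_1=(1,0,\dots,0)$ and $\xi$ is the first coordinate. Let $z_1,\dots,z_n$ be the corresponding holomorphic coordinates on the open orbit, scaled so that $L_\lambda=\{|z_1|=\dots=|z_n|=1\}$. Then $z_1$ has order $\langle\xi,v_j\rangle$ along $D_j$, and the complement of $\bigcup_{j\ne1}D_j$ is $\C\times(\C^*)^{n-1}$. We choose the invariant K\"ahler structure $J$ so that, near $L_\lambda$, the form $\omega$ is a constant multiple of $\sum_ad\log|z_a|\wedge d\arg z_a$. To achieve this, replace the symplectic potential \cite{Ab} near $\lambda$ by its regularized maximum with a shallow round paraboloid.

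Let $C\subset\C^*$ be a small exact perturbation of the unit circle, crossing it at two points $x_+,x_-$. The two curves bound two lunes of area $\epsilon$. Label the points so that the lunes are holomorphic strips from $x_+$ to $x_-$. By Stokes' theorem, every nonconstant holomorphic strip in $\C^*$ between the two curves runs from $x_+$ to $x_-$.

Put $L_0=L_\lambda$ and $L_1=C^n$. These are Hamiltonian isotopic. For $x\in L_0\cap L_1$, let $|x|$ be the number of coordinates equal to $x_+$. A holomorphic strip $u$ from $x$ to $y$ has intersection numbers $m_j=u\cdot D_j\ge0$, and Stokes' theorem gives
\begin{equation}\label{e:area}
\omega(u)=\sum_jm_j\ell_j+\epsilon(|x|-|y|).
\end{equation}
Likewise a disk on $L_0$ or $L_1$ has area $\sum_jm_j\ell_j$.

Let $\hbar>0$ be a lower bound for all $\ell_j$, all positive differences $\ell_j-\ell_1$, and the areas of all nonconstant holomorphic spheres. Take $0<\tau<\epsilon<\hbar/(n+1)$. Then {\bf (H1)} holds. Put $b(x)=\ell_1-\epsilon-\tau>0$ if the first coordinate of $x$ is $x_-$, and $b(x)=0$ otherwise. We check {\bf (H2)} for a nonconstant holomorphic strip $u$.

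If $z_1\circ u$ does not run from $x_-$ to $x_+$, then $\fa(u)\ge\omega(u)\ge\epsilon>\tau$ by \eqref{e:area}. Otherwise $z_1\circ u$ has a zero or a pole, so $m_j>0$ for some $j$ with $\langle\xi,v_j\rangle\ne0$. Unless $(m_j)=(1,0,\dots,0)$, condition \eqref{e:xi} gives $\sum_jm_j\ell_j\ge\ell_1+\hbar$, and again $\fa(u)>\tau$.

In the remaining case $u$ lies in $\C\times(\C^*)^{n-1}$. By \eqref{e:area}, $\fa(u)-\tau$ is $\epsilon$ times the number of nonconstant maps among $z_2\circ u,\dots,z_n\circ u$. Suppose that they are all constant. The map $z_1\circ u$ has one zero, so it covers once the region $\Omega$ lying inside both curves. This region already has area $\ell_1-\epsilon=\omega(u)$, so no other region is covered. Thus $z_1\circ u$ is the Riemann map onto $\Omega$ from $x_-$ to $x_+$, which is unique up to translation. The linearized operator of such a strip is the sum of a surjective operator of index one and $n-1$ invertible operators. This proves {\bf (H2)}.

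We have found exactly one minimal strip $v_{x'}$ from $(x_-,x')$ to $(x_+,x')$ for each $x'\in\{x_\pm\}^{n-1}$, and no others. The reversed strip, suitably oriented, is an element $\kappa_{x'}\in\mc A$ with $v_{x'}\kappa_{x'}=1_{(x_-,x')}$ and $\kappa_{x'}v_{x'}=1_{(x_+,x')}$. So $\kappa=\sum\kappa_{x'}$ satisfies \eqref{e:contr}, and Proposition \ref{p:key} applies.
\end{proof}

\begin{rem}\label{r:sharp}
Suppose that every $D_i$ has infinite order modulo $\Gamma_i(\lambda)$. For each value $c$ among the $\ell_i$, choose a homomorphism $\phi_c:H^2(M;\Z)\to\C$ that vanishes on the $D_j$ with $\ell_j>c$ and on no $D_i$ with $\ell_i=c$. The Novikov series $a_i=\sum_c\phi_c(D_i)q^c$ has lowest exponent $\ell_i$, and $\sum_ia_iv_i=0$. So the bulk-deformed potential $\sum_ia_ie^{\langle v_i,\cdot\rangle}$ has a critical point at the origin. By \cite[Theorem 1.1]{WW}, this implies that $L_\lambda$ is non-displaceable. The same holds for the product of $L_\lambda$ with equators in two-spheres of any area, so $L_\lambda$ is not stably displaceable.

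If every subset of the normals generates a saturated sublattice, the groups $H^2(M;\Z)/\Gamma_i(\lambda)$ are torsion-free, and we have determined all stably displaceable fibers. In general we leave undecided the fibers for which no $D_i$ lies in $\Gamma_i(\lambda)$ but a nonzero multiple of some $D_i$ does.
\end{rem}

\subsection{Projective unitary groups and products}

\begin{proof}[Proof of Corollary \ref{c:PU}]
The group $L=PU(r)$ is a monotone spin Lagrangian in the projective space $M$ of $r\times r$ matrices. Lifting to the sphere gives $\pi_2(M,L)=\pi_1(U(r))=\Z$. So a character $\chi$ only rescales the Novikov variable, and does not affect whether Floer homology vanishes. By \cite[Theorem 4.11]{Sm}, $HF(L;\Bbbk)\ne0$ if and only if $\Bbbk$ has prime characteristic $p$ and $r$ is a power of $p$. Part (1) follows from Corollary \ref{c:fields}.

For (2), scale the factors of $\CP^3\times\CP^8$ so that $PU(2)\times PU(3)$ is monotone. Over any field one of the two factors has zero Floer homology. By the K\"unneth formula and Corollary \ref{c:fields}, the product is stably displaceable. Hence $PU(2)\times(PU(3)\times\T^k)$ is displaceable in $\CP^3\times(\CP^8\times\T^{2k})$, for some $k$ and a sufficiently large torus. But $PU(2)$ has nonzero Floer homology in characteristic two, and $PU(3)\times\T^k$ has nonzero Floer homology in characteristic three. So neither is displaceable.
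\end{proof}

\appendix
\section{Regularity of weak solutions}\label{s:reg}

We include the standard hole-filling argument, since our strips are not assumed to be continuous.

\begin{lemma}
A strip with boundary on closed Lagrangians $L_0,L_1$ which satisfies \eqref{e:pde} is smooth.
\end{lemma}

\begin{proof}
Let $B_{2r}$ be a disk in $Z$, or a half-disk centered on $\partial Z$, and put $\mc E(r)=\int_{B_r}|du|^2$. Let $\eta$ be a cut-off function supported in $B_{2r}$ and equal to one on $B_r$, with $|d\eta|\le2/r$. By \eqref{e:energy}, $\mc E(r)\le C\int\eta\,u^*\omega+Cr^2$. We use Wente's inequality \cite{We},
\[
\Big|\int f\,dg\wedge dh\Big|\le C\|df\|_{L^2}\|dg\|_{L^2}\|dh\|_{L^2},\qquad f\in W_0^{1,2}\cap L^\infty,\quad g,h\in W^{1,2}.
\]

In the interior, write $\omega=\sum a_{jk}\,dx_j\wedge dx_k$, and let $\bar a_{jk}$ be the mean of $a_{jk}(u)$ on $B_{2r}$. By the inequalities of Wente and Poincar\'e, the terms with coefficient $a_{jk}(u)-\bar a_{jk}$ contribute at most $C\mc E(2r)^{3/2}$. Integrate the terms with coefficient $\bar a_{jk}$ by parts, subtracting from $u_j$ its mean on $B_{2r}\setminus B_r$. They contribute at most $C(\mc E(2r)-\mc E(r))$.

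At the boundary, Weinstein's neighborhood theorem lets us write $\omega=d(\sum g_j\,dx_j)+\sum a_{jk}\,dx_j\wedge dx_k$, with all $g_j$ and $a_{jk}$ vanishing on $L_i$. Then $g_j(u)$ and $a_{jk}(u)$ have zero trace on $B_{2r}\cap\partial Z$. So Poincar\'e's inequality applies without subtracting means, and integration by parts gives no boundary term. The same two estimates follow.

In both cases
\[
\mc E(r)\le C\big(\mc E(2r)-\mc E(r)\big)+C\mc E(2r)^{3/2}+Cr^2.
\]
For small $r$ this gives $\mc E(r)\le\vartheta\,\mc E(2r)+Cr^2$ with $\vartheta<1$, uniformly in the center. By Morrey's lemma, $u$ is H\"older continuous up to the boundary. In a small chart adapted to $L_i$ and $J$, the equation is now a uniformly small perturbation of the standard one, with bounded right-hand side. The Calder\'on--Zygmund estimate gives $u\in W^{1,4}_{\rm loc}$, and elliptic bootstrapping \cite[Appendix B]{MS} gives smoothness.
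\end{proof}

\end{document}
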